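\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\title{Fourth powers in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B25, 11D41, 11G50}
\keywords{Rudin's conjecture, perfect powers, effective height bounds}
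\begin{document}

\begin{abstract}
Rudin's conjecture and its extension to higher powers predict that $N$ consecutive terms of an arithmetic progression contain $O(N^{1/k})$ perfect $k$-th powers. Assuming the Lindel\"of hypothesis for quadratic Dirichlet $L$-functions, we obtain the predicted exponent for $k=4$, uniformly in the progression. Unconditionally, we show that for large $N$ a primitive progression with at least $N^{1/4+\epsilon}$ fourth powers has common difference at most $\exp(N^{O(1)})$.
\end{abstract}

\maketitle

\section{Introduction}

For integers $a$ and $q\geq1$, let $Q_k(N;q,a)$ be the number of positive $k$-th powers among $a+q,\ldots,a+Nq$, and let $Q_k(N)$ be its maximum over all $a$ and $q$. The progression $1,\ldots,N$ shows that $Q_k(N)\geq\lfloor N^{1/k}\rfloor$. Rudin \cite{Ru} conjectured that this is the true order for $k=2$; for higher powers see \cite{BGP,BD}.

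\begin{conj}\label{conj}
For each $k\geq2$ we have $Q_k(N)\ll_k N^{1/k}$.
\end{conj}

Bombieri, Granville and Pintz \cite{BGP} proved that $Q_2(N)\leq N^{2/3+o(1)}$, and Bombieri and Zannier \cite{BZ} lowered the exponent to $3/5$. For $k\geq4$ the method of \cite{BGP} gives $Q_k(N)\leq N^{1/2+o(1)}$. Shkredov and Solymosi \cite{SS} went below the square root for higher powers under the uniformity conjecture for rational points. Bourgain and Demeter \cite{BD} proved the conjectured bound when $q$ has boundedly many divisors, so the difficulty lies with very large and highly composite $q$. The $abc$ conjecture excludes these: this is immediate for $k\geq4$, and Kravatskiy \cite{Kr} recently treated $k=2$.

We obtain the conjectured exponent for fourth powers without any Diophantine hypothesis. The result is not unconditional. It assumes the following case of the Lindel\"of hypothesis, which is a consequence of the generalized Riemann hypothesis:
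\begin{equation}\label{LH}\tag{LH}
L(\tfrac12+it,\chi)\ll_\epsilon \big(d(1+|t|)\big)^\epsilon\quad\text{for all real primitive characters $\chi$ of conductor $d>1$.}
\end{equation}

\begin{thm}\label{thm:main}
Assume \eqref{LH}. Then $Q_4(N)\ll_\epsilon N^{1/4+\epsilon}$ for every $\epsilon>0$.
\end{thm}

The first half of the proof is an unconditional height bound.

\begin{thm}\label{thm:height}
There is an absolute constant $C$ with the following property. If $\gcd(a,q)=1$, $Q_4(N;q,a)\geq N^{1/4+\epsilon}$ and $N$ is large in terms of $\epsilon$, then $\max(|a|,q)\leq\exp(N^C)$.
\end{thm}

Bounding rational points through modular abelian varieties is an idea developed by von K\"anel \cite{vK} and Alp\"oge \cite{Al}; see also \cite[Section 3]{BB}. Alp\"oge uses a hypergeometric family and potential modularity over totally real fields of odd degree. We reach another hypergeometric family by a correspondence in the style of Bogomolov and Tschinkel \cite{BT}. Our fields have even degree, so a Shimura curve is available only at the price of a condition at some finite place. Having more than $N^{1/4+\epsilon}$ fourth powers lets us meet it.

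In the second half we view the signs of the square roots of the terms, modulo the primes dividing $q$, as a binary code. Pad\'e approximation shows that the code is very well balanced. The linear programming bound \cite{MRRW} then forces $q$ to have many small prime factors. These primes satisfy many quadratic conditions, and \eqref{LH} shows that there are too few of them. This last step, Claim~\ref{claim:sparse}, is the only use of \eqref{LH}. The argument does not give the exponent $1/k$ for $k>4$.

\section{Heights of Shimura curves}

Write $h$ for the absolute logarithmic Weil height and $\hF$ for the stable Faltings height. We use the following standard facts about abelian varieties of dimension $g$.

\begin{enumerate}[(H1)]
\item If $A$ and $A'$ are isogenous over a number field $L$, there is an isogeny $A\to A'$ of degree at most $\big((14g)^{64g^2}[L:\Q]\max(1,\hF(A),\log[L:\Q])^2\big)^{1024g^3}$ \cite{GR}. An isogeny of degree $\nu$ changes $\hF$ by at most $\frac12\log\nu$. The height is additive in products and is at least $-O(g)$. All homomorphisms are defined over the field of the $3$-torsion points.
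\item Fix $g$ and a sufficiently divisible level. Theta constants embed the moduli space of principally polarized abelian varieties with that level in projective space \cite{Ig}, and the point attached to $A$ has height $\ll\max(1,\hF(A))$ \cite{Pa}.
\item Fix $g$. If $A$ has complex multiplication by an order of discriminant $D$, then $\hF(A)\ll|D|^{O(1)}$ \cite{Ts}, and $A$ is defined over a field of degree $\ll|D|^{O(1)}$.
\end{enumerate}

Javanpeykar \cite{Ja} bounded the height of a cover of $\PP^1$ polynomially in its degree. We also need polynomial dependence on the branch points.

\begin{lem}\label{lem:cover}
Let $X/\overline\Q$ have genus $g\geq1$, and let $x\colon X\to\PP^1$ have degree $d$ and be unramified outside $\mathcal B\cup\{\infty\}$. Then
$$\hF(\Jac X)\ll g\Big(\sum_{\beta\in\mathcal B}(1+h(\beta))+d\log 2d+\log 2g\Big).$$
\end{lem}
\begin{proof}
Work over a number field over which $X$ has a semistable model dominating the standard model of $\PP^1$. Give $H^0(X,\Omega^1)$ the norms $\|\cdot\|_v$ defined by this model at the finite places and by integration at the infinite places. Its Arakelov degree is $\hF(\Jac X)+O(g)$. For a nonzero form $\omega=f\,dx$, the function
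$$P(x)=\operatorname{Norm}(f)\prod_{\beta\in\mathcal B}(x-\beta)^d$$
is a nonzero polynomial.

Let $v$ be finite. At each extension of the Gauss valuation, the ramification index is $1$, so the different divides the local degree by Lenstra's inequality \cite[Proposition 4.1.1]{Ja}. Hence $|f|\leq\|\omega\|_v/|d!|_v$ there. Let $v$ be infinite. The mean value inequality gives $|f|\ll\|\omega\|_v/\min(1,\operatorname{dist}(x,\mathcal B))$ on every sheet, and the logarithm of the reciprocal of the denominator has mean $O(|\mathcal B|)$ on the unit circle.

These estimates bound the Gauss norms and Mahler measures of $P$, which dominate its leading coefficient. By the product formula, the normalized sum of the $\log\|\omega\|_v$ is at least
$-\sum h(\beta)-\log d!-O(1+|\mathcal B|)$.
This holds for every nonzero $\omega$ over $\overline\Q$. By the absolute Minkowski theorem \cite{Zh}, for some $\omega$ the same sum is at most $-\hF(\Jac X)/g+O(\log 2g)$.
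\end{proof}

\begin{prop}\label{prop:shimura}
Let $F$ be a totally real field of even degree $n$, and let $\p$ be a prime with $F_\p=\Q_p$. Let $B/F$ be the quaternion algebra ramified exactly at $\p$ and at all real places but one. Let $\OO$ be a maximal order and $\Gamma$ a subgroup of its group $\OO^1$ of units of norm one. Suppose that $\operatorname{disc}F$, $p$ and $[\OO^1:\Gamma]$ are at most $M$. Then each simple factor of $\Jac(\Gamma\backslash\mathfrak H)$ is isogenous to an abelian variety $A'$ over a number field $L$ with
$\hF(A')\leq M^{O_n(1)}$ and $\log[L:\Q]\leq M^{O_n(1)}$.
\end{prop}
\begin{proof}
Call a quantity \emph{small} if it is at most $M^{O_n(1)}$. For each squarefree positive multiple $m$ of $p$, the field $F(\sqrt{-m})$ embeds in $B$. As $B$ ramifies at a finite place, there is $\xi_m\in\OO$ with $\xi_m^2=-m$ \cite{CF}. Put $\xi=\xi_p$.

Write $B\otimes\R=M_2(\R)\times\mathbb H^{n-1}$, and identify the upper half-plane $\mathfrak H$ with the $\mathrm{SL}_2(\R)$-conjugacy class of $\xi/\sqrt p$. For $z\in\mathfrak H$, define a complex structure on $B\otimes\R$ by left multiplication by $z$ on the first factor and right multiplication by $\xi/\sqrt p$ on the others. Then $\operatorname{Tr}_{F/\Q}\operatorname{trd}(x\xi\bar y)$ is an $\OO^1$-invariant Riemann form on $A_z=(B\otimes\R)/\OO$. By Zarhin's trick, the family $(A_z\times A_z^\vee)^4$ has an $\OO^1$-invariant principal polarization.

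Replace $\Gamma$ by a subgroup of bounded index that fixes a level structure as in (H2). The theta constants then give a map from $X=\Gamma\backslash\mathfrak H$ to a fixed projective space with nowhere vanishing differential. Its degree $\delta$ and the genus of $X$ are $O_n(\operatorname{area}X)$, so they are small by Shimizu's area formula.

Let $z_m$ be the fixed point of $\xi_m$. The variety $A_{z_m}$ has complex multiplication by $\OO_F[\xi_m]\otimes_{\OO_F}\OO_F[\xi]$. For small $m$, its theta point therefore has small height and small degree, by (H2) and (H3). The image of $z_m$ in $X$ determines $F(\sqrt{-m})$, so each point of $X$ arises from at most $n$ values of $m$.

Fix a nonconstant ratio $x$ of two theta constants, and let $y$ be any nonconstant such ratio. They satisfy an irreducible equation $G_y(x,y)=0$ of degree at most $\delta$ in each variable. By B\'ezout's theorem, $G_y$ is determined up to scaling, among polynomials of its bidegree, by any $2\delta^2+1$ of its zeros. Take these zeros among the images of the $z_m$ with $m$ small. Cramer's rule shows that $G_y$ has small height and is defined over a field whose degree has small logarithm.

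At each point of $X$ some $y$ is finite with $dy\neq0$. So each finite branch point of $x$ is a root of the discriminant or leading coefficient, with respect to $y$, of some $G_y$. Lemma~\ref{lem:cover} now shows that $\hF(\Jac X)$ is small. There are at most $d!^{\,b}$ pointed covers of degree $d$ with $b$ given branch points, so $X$ also has a field of definition whose degree has small logarithm. Finally, apply (H1) to $\Jac X$ and $A'\times A''$, where $A'$ is a simple abelian subvariety and $A''$ is a complement.
\end{proof}

\section{Bounding the common difference}

Let $U=\PP^1\setminus\{0,1,\infty\}$. For $\lambda\in U$, let $A_\lambda$ be the part of the Jacobian of
$$y^8=x(x-1)^6(x-\lambda)^4$$
on which $y\mapsto\zeta_8y$ has primitive eighth roots of unity as eigenvalues. The exponents at $0,1,\lambda,\infty$ are $(1,6,4,5)/8$. Their multiples by any odd $j$ have fractional parts with sum $2$; this is one of the standard quadruples of Aoki and Shioda \cite{AS}. Hence the eigenspaces $V_j\subset H^1(A_\lambda,\overline\Q_7)$, for $j\in(\Z/8)^\times$, have dimension $2$ and Hodge numbers $(1,1)$.

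The group $\Pi=\pi_1(U_{\Q(\sqrt2)})$ preserves the pair $\{V_j,V_{-j}\}$, and the cup product makes $V_{-j}$ dual to $V_j$. So $\Pi$ normalizes $\mathfrak{sl}(V_j)\subset\mathfrak{sp}(V_j\oplus V_{-j})$. This gives $r_j\colon\Pi\to\PGL_2(\overline\Q_7)$, which over $\Q(\zeta_8)$ is the projectivization of $V_j$. Write $\bar r_j$ for its reduction. For a number field $F\ni\sqrt2$ and $\lambda\in U(F)$, write $r_{j,\lambda}$ and $\bar r_{j,\lambda}$ for the specializations to $G_F$.

\begin{lem}\label{lem:family}
Let $j\in\{1,3\}$, let $F\ni\sqrt2$ be totally real, and let $\lambda\in U(F)$.
\begin{enumerate}[(1)]
\item If $v\nmid14$, then $r_{j,\lambda}(I_v)$ is cyclic, of order dividing $8$ and independent of $j$. It is trivial if $8\mid v(\lambda)$ and $4\mid v(1-\lambda)$, and has order at least $4$ if $v(\lambda)\in\{1,2,3\}$.
\item If this order is at least $4$ and $F_v=\Q_p$ with $p\equiv7\pmod 8$, then the decomposition group has dihedral image of order $8$ or $16$ under both $r_{j,\lambda}$ and $\bar r_{j,\lambda}$.
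\item $r_{j,\lambda}$ lifts to a totally odd $\rho_{j,\lambda}\colon G_F\to\mathrm{GL}_2(\overline\Q_7)$, whose restriction to $G_{F(\zeta_8)}$ is a twist of $V_j$ by a character of finite order.
\item The image $G_j$ of $\bar r_j$ has a nonabelian simple subgroup $S_j$ of index at most $2$, and the geometric image of $(\bar r_1,\bar r_3)$ contains $S_1\times S_3$.
\end{enumerate}
\end{lem}
\begin{proof}
The local monodromies $g_0,g_1,g_\infty$ on $V_j$ have eigenvalue ratios $\zeta_8^{5j},\zeta_8^{2j},\zeta_8^{j}$ \cite{DM}, hence projective orders $8,4,8$. If $\lambda$ meets $t\in\{0,1,\infty\}$ with multiplicity $e$ at $v\nmid14$, the image of inertia is generated by a conjugate of $r_j(g_t)^e$; if it meets none, the image is trivial \cite{Be}. This gives (1). In (2), Frobenius acts on this cyclic group by the $p$-th power, that is, by inversion.

By Tate's lifting theorem, $r_{j,\lambda}$ has a lift whose determinant has finite order. Twist it by the inverse square root of the pro-$7$ part of the cyclotomic character. Since $\det V_j$ is the inverse cyclotomic character up to finite order, the resulting lift differs from $V_j$ by a character of finite order. If $c$ is a complex conjugation, the form $\langle x,cy\rangle$ on $V_j$ is symmetric, and $c$ acts on $\mathfrak{sl}(V_j)$ as minus the adjoint for this form. This is not the identity, so the lift is odd. This proves (3).

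After a twist, $g_1$ is a pseudo-reflection, and the eigenvalues of $g_0$ and $g_\infty^{-1}$ are disjoint sets of eighth roots of unity. They remain disjoint modulo $7$, so the geometric image of $\bar r_j$ is irreducible. It is generated by two elements of order $8$. By Dickson's classification, both it and its normalizer lie between $S_j=\mathrm{PSL}_2(\F)$ and $\PGL_2(\F)$ for a finite field $\F$ of characteristic $7$. If (4) failed, Goursat's lemma would show that $\bar r_1$ and $\bar r_3$ agree geometrically up to conjugation and a field automorphism. But $\operatorname{tr}^2/\det$ takes the distinct values $2\pm\sqrt2\in\F_7$ on $\bar r_1(g_0)$ and $\bar r_3(g_0)$.
\end{proof}

Call $(F,\lambda,\p)$ \emph{$M$-admissible} if the following hold:
\begin{itemize}
\item $F\ni\sqrt2$ is totally real, has degree at most $16$, and is unramified outside $M$;
\item $\lambda\in U(F)$ satisfies $8\mid v(\lambda)$ and $4\mid v(1-\lambda)$ for all $v\nmid M$;
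\item $F_\p=\Q_p$ and $v_\p(\lambda)\in\{1,2,3\}$, where $p\mid M$, $p\equiv15\pmod{56}$, and $p$ exceeds a suitable absolute constant.
\end{itemize}
The next lemma makes the prime-switching step of Taylor's potential modularity method \cite{Ta} quantitative in this setting.

\begin{lem}\label{lem:switch}
Let $(F,\lambda,\p)$ be $M$-admissible. There are a totally real extension $F'/F$ of bounded degree and discriminant $M^{O(1)}$, a prime $\p'\mid\p$ with $F'_{\p'}=\Q_p$, and $\lambda'\in U(F')$, such that $\bar r_{1,\lambda'}$ is conjugate to $\bar r_{1,\lambda}|_{G_{F'}}$ and the image of $\bar r_{3,\lambda'}$ is a $2$-group.
\end{lem}
\begin{proof}
Let $\Sigma$ be a Sylow $2$-subgroup of $G_3$, and let $G_1^0$ be the geometric image of $\bar r_1$. Let $\pi_1(U_F)$ act on $G_1^0\times G_3/\Sigma$ by
$$\gamma(g,x)=\big(\bar r_1(\gamma)\,g\,\bar r_{1,\lambda}(\gamma)^{-1},\ \bar r_3(\gamma)x\big),$$
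where $\bar r_{1,\lambda}$ is inflated from $G_F$. This defines a cover $Z\to U$, geometrically connected by Lemma~\ref{lem:family}(4). The image $\lambda'$ of a point of $Z(F')$ has the two required properties. By Sylow's theorem, $Z(F_v)\neq\emptyset$ whenever $\bar r_{3,\lambda}(G_{F_v})$ is a $2$-group. This holds at the real places and at $\p$.

Over a Galois extension $L/F$ of bounded degree and discriminant $M^{O(1)}$, the cover $Z$ becomes isomorphic to a fixed cover $Z_0$. Only finitely many descent isomorphisms and real forms occur. On a real projective curve with a real point, every divisor of large degree is equivalent to a sum of distinct real points \cite[Section 2]{Sc}. So we can fix $m$ such that the pullback $\mathcal L$ of $\OO(m)$ to the completion of $Z$ is very ample, and at each real place has a nonempty open cone of sections whose zeros are real, simple and in $Z$. These cones come from a fixed finite list.

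Fix a basis of the sections of $\mathcal L$ for $Z_0$. Multiply it by a reduced basis of $\OO_L$ and take traces. This gives an $F$-basis $f_1,\ldots,f_n$ of the sections for $Z$, whose transition matrix has height $O(\log M)$. In particular this matrix and its inverse have size $M^{O(1)}$ at every place.

Fix $z_0\in Z(F_\p)$. As $p$ is large, the completion of $Z_0$ has a smooth model above $p$ on which $\mathcal L$ is very ample. Some integral section on this model vanishes at $z_0$ with unit derivative. Express it in a basis of the saturated sublattice of $\sum\Z_pf_i$ that vanishes at $z_0$. We find $f_0$ in that sublattice whose derivative at $z_0$ has size at least $M^{-O(1)}$. By Hensel's lemma, there is $p^\nu=M^{O(1)}$ such that every $f\equiv f_0\pmod{p^\nu}$ has exactly one zero in a suitable disc around $z_0$. By uniqueness, this zero is $F_\p$-rational.

The lattice $\p^\nu\subset F\otimes\R$ has covering radius $M^{O(1)}$. So there is $f=\sum c_if_i$, with $c_i\in\OO_F$ of height $O(\log M)$, which satisfies this congruence and lies in the cone at every real place. Let $F'$ be generated by its $F_\p$-rational zero. Then $F'$ is totally real of bounded degree. The image $\lambda'$ of the zero is a root of the norm of $f$, so $h(\lambda')\ll\log M$. Apart from a fixed set and the divisors of $M$, the field $F'$ ramifies only where $\lambda'$ meets $0,1,\infty$. Its discriminant is therefore $M^{O(1)}$.
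\end{proof}

We use the following modularity lifting theorem \cite[Th\'eor\`eme 3.2.2]{BrD}, which rests on work of Kisin, Gee, and Barnet-Lamb, Gee and Geraghty. Let $F$ be totally real, and let $\rho\colon G_F\to\mathrm{GL}_2(\overline\Q_7)$ be totally odd, finitely ramified, and potentially semistable above $7$ with all Hodge--Tate weights $\{0,1\}$. If $\bar\rho$ is modular and irreducible on $G_{F(\zeta_7)}$, then $\rho$ comes from a Hilbert eigenform of parallel weight $2$.

\begin{prop}\label{prop:lambda}
If $(F,\lambda,\p)$ is $M$-admissible, then $h(\lambda)\leq M^{O(1)}$.
\end{prop}
\begin{proof}
Take $F',\p',\lambda'$ from Lemma~\ref{lem:switch}. By Lemma~\ref{lem:family}(1) and (2), both $\bar r_{1,\lambda'}$ and $\bar r_{3,\lambda'}$ map the decomposition group at $\p'$ onto a nonabelian $2$-group. As $p\equiv1\pmod7$, both are irreducible on $G_{F'(\zeta_7)}$.

The representation $\bar\rho_{3,\lambda'}$ is odd and dihedral, hence modular. So $\rho_{3,\lambda'}$ is modular. The Frobenius polynomials on $V_1$ and $V_3$ are Galois conjugate, so a conjugate eigenform has projective representation $r_{1,\lambda'}$ on $G_{F'(\zeta_8)}$. If $\bar r_{1,\lambda'}$ has nonsolvable image, this restriction has trivial centralizer and extends uniquely to $G_{F'}$; thus $\bar\rho_{1,\lambda'}$ is modular. If the image is solvable, the same conclusion follows from the Langlands--Tunnell theorem. Applying the lifting theorem again, $\rho_{1,\lambda}|_{G_{F'}}$ comes from a cuspidal representation $\pi$ of parallel weight $2$.

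We now use local--global compatibility \cite{Ca,Sa}. The component $\pi_{\p'}$ is supercuspidal. For $v\nmid14M$, the component $\pi_v$ is a twist of an unramified representation. For every other $v$, a twist of $\pi_v$ has bounded conductor exponent. Indeed, for $v\nmid14$ its projective parameter is tame. For $v\mid14$, only finitely many local fields and projective inertial types occur, since $A_\lambda$ becomes semistable over an extension of bounded degree.

The degree of $F'$ is even. By Jacquet--Langlands, $\pi$ transfers to the algebra $B/F'$ ramified at $\p'$ and at all real places but one. Twisting does not affect elements of norm one. So the transfer has a vector fixed by the norm-one principal congruence subgroup of level $(14M)^{O(1)}$.

By \cite{Ca}, the restriction of $V_1$ to an open subgroup of $G_{F'}$ occurs in the cohomology of a Shimura curve for $B$. The components of this curve are covered by curves as in Proposition~\ref{prop:shimura}, with $M^{O(1)}$ in place of $M$. Each geometric isotypic component of $A_\lambda$ is stable under $\zeta_8$, so it contributes to $V_1$. By Faltings' isogeny theorem \cite{Fa}, every simple factor of $A_\lambda$ is thus a factor of the Jacobian of one of those curves. Proposition~\ref{prop:shimura} and (H1) give $\hF(A_\lambda)\leq M^{O(1)}$.

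The family is not isotrivial: its geometric monodromy is infinite, since no finite subgroup of $\PGL_2(\mathbb C)$ has $S_1$ as a subquotient. Hence $h(\lambda)\ll\max(1,\hF(A_\lambda))$, by (H2) and Zarhin's trick.
\end{proof}

From now on, $\gcd(a,q)=1$ and $S$ is the set of $n\in[1,N]$ with $a+qn=x_n^4$ for a positive integer $x_n$. Put $K=|S|$, and let $c(m)$ count the pairs $(n,n')\in S^2$ with $n\equiv n'\pmod m$. For odd squarefree $m>1$, the eigenvalues of the circulant matrix of Jacobi symbols are Gauss sums. So for $|\alpha_n|,|\beta_n|\leq1$,
\begin{equation}\label{eq:bilinear}
\Big|\sum_{n,n'\in S}\alpha_n\beta_{n'}\leg{n-n'}{m}\Big|\leq\sqrt m\,c(m).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Each nonzero difference $n-n'$ has at most three prime factors above $N^{1/4}$. By averaging, there is a prime $p\equiv15\pmod{56}$ in $(N^{1/4},2N^{1/4}]$ with $c(p)\ll K^2N^{-1/4}\log N$. In particular each class modulo $p$ contains $o(K)$ elements of $S$.

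Discard the class, if any, on which $p\mid x_n$. Split the rest of $S$ into three consecutive blocks of size at least $K/4$. Since $K/4>p$, the last block contains $n_3<n_4$ with $n_3\equiv n_4\pmod p$. As $p^4>N$, we have $e=v_p(n_4-n_3)\in\{1,2,3\}$. By \eqref{eq:bilinear}, there are $n_1$ in the first block and $n_2\not\equiv n_4\pmod p$ in the second such that $(n_2-n_1)(n_4-n_1)$ is a nonzero square modulo $p$.

Write $x_i=x_{n_i}$, $d_{ij}=n_j-n_i$ and $M=2\prod_{i<j}d_{ij}\leq2N^6$. The $x_i$ are pairwise coprime outside $M$. Define totally real numbers $t,u$ by
$$t^2=\frac{d_{34}x_2^4}{d_{23}x_4^4},\qquad u^2=\frac{d_{34}d_{12}}{d_{23}d_{14}}.$$
Since $x_i^4=a+qn_i$, we have
\begin{equation}\label{eq:tu}
1+t^2=\frac{d_{24}x_3^4}{d_{23}x_4^4},\qquad 1+u^2=\frac{d_{13}d_{24}}{d_{23}d_{14}},\qquad t^2-u^2=\frac{d_{34}d_{24}x_1^4}{d_{23}d_{14}x_4^4}.
\end{equation}
Put
$$\zeta=\frac{(1+it)(1-iu)}{(1-it)(1+iu)}=1+\frac{2i(t-u)}{(1-it)(1+iu)},\qquad \eta^4=\zeta,\qquad\lambda=-\Big(\frac{\eta-1}{\eta+1}\Big)^2.$$
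We have $\zeta\neq1$, so $\lambda\in U$. Every conjugate of $\eta$ has modulus $1$, so $F=\Q(\sqrt2,\lambda)$ is totally real. We check that it is admissible for a suitable choice of $\eta$.

The field $\Q(i,\sqrt2,t,u)$ is unramified outside $M$. At a place $v\nmid M$ of this field, \eqref{eq:tu} shows that $v(\zeta)$ and $v(\zeta-1)$ are multiples of $4$. So adjoining $\eta$ causes no ramification at $v$, and any positive valuation of $\eta\pm1$ or $\eta\pm i$ equals $v(\zeta-1)$. Since $1-\lambda=2(\eta^2+1)/(\eta+1)^2$, we get $8\mid v(\lambda)$ and $4\mid v(1-\lambda)$.

With $s=(\eta+\eta^{-1})/2$, we have $\lambda=(1-s)/(1+s)$ and
$$4s^2(1-s^2)=\frac{(t-u)^2}{(1+t^2)(1+u^2)}\in\Q(tu).$$
Thus $[F:\Q]\leq16$. By the choice of $n_1,n_2$, the field $\Q(tu)$ embeds in $\Q_p$, where the right side has valuation $e$ by \eqref{eq:tu}. Hensel's lemma gives a root $s\in\Q_p$ with $v_p(1-s)=e$, and we choose $\eta$ accordingly. Also $\sqrt2\in\Q_p$. This gives a prime $\p$ for which $(F,\lambda,\p)$ is $M$-admissible.

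By Proposition~\ref{prop:lambda}, $h(\lambda)\leq N^{O(1)}$. The formulas above give $h(a/q)\ll h(\lambda)+\log N$.
\end{proof}

\section{Local sign patterns}

We first dispose of small $q$ by a Vandermonde argument; compare Konyagin and Steger \cite{KS}.

\begin{lem}\label{lem:small}
We have $K\ll N^{1/4}\log 2q$.
\end{lem}
\begin{proof}
Let $q'=q/\gcd(q,4)$. Modulo each prime power exactly dividing $q'$, the $x_n$ occupy at most four classes. Suppose $m\geq2$ of them lie in an interval of length $q'^{1/4}/3$. The product of their differences gives
$\binom m2(\tfrac14\log q'-1)\geq(\tfrac{m^2}8-\tfrac m2)\log q'$,
so $m\leq1+\log q'$. All the $x_n$ lie in an interval of length $(qN)^{1/4}$.
\end{proof}

Put $y_n=x_n^2$ and $\tau=4a/q$. Let $V$ consist of the primes $v$ with $|\tau|_v>1$, together with the real place if $|\tau|\geq8N$. Set
$$w_v=\log|\tau|_v,\qquad H=\sum_{v\in V}w_v.$$
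For $v\in V$ the binomial series $(1+4n/\tau)^{1/2}$ converges in $\Q_v$, and its square is $y_n^2/a$. Fix $\sqrt a\in\Q_v$ and define signs by $y_n=\varepsilon_n(v)\sqrt a\,(1+4n/\tau)^{1/2}$. For odd $p\mid q$ this says $y_n\equiv\varepsilon_n(p)\sqrt a\pmod p$.

For a tuple $T\in S^r$, put $\varepsilon_T(v)=\prod_{n\in T}\varepsilon_n(v)$ and $b_T=\sum_{v\in V}w_v\varepsilon_T(v)$. Call $T$ \emph{trivial} if each entry occurs an even number of times. The next lemma is a form of Weil's decomposition theorem (see \cite{Bo}), and its leading constant is essential for us.

\begin{lem}\label{lem:bias}
If $r$ is even and $T\in S^r$ is nontrivial, then $|b_T|\leq\sqrt{rH\log(8N)}+O_r(\log 2N)$.
\end{lem}
\begin{proof}
We may assume the entries of $T$ are distinct. Let $P(z)=\prod_{n\in T}(z+4n)$, and expand $\sqrt P=z^{r/2}\sum_{i\geq0}c_iz^{-i}$. Here $c_i\in\Z$ and $|c_i|\leq2^r(4N)^i$. Let $B_j/A_j$ be the convergents of the continued fraction of $\sqrt P$ in $\Q((1/z))$, with $d_j=\deg A_j$. Then $A_j\sqrt P-B_j$ has exact order $z^{-d_{j+1}}$. Since $A_j^2P-B_j^2$ is a nonzero polynomial, $d_{j+1}-d_j\leq r/2$.

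Write $d=d_j$. Up to scaling, $A_j$ is the only polynomial of degree at most $d$ for which $A_j\sqrt P$ has no terms $z^{-1},\ldots,z^{-d}$. So its coefficient vector spans the kernel of $(c_{i+l+r/2})_{1\leq l\leq d,\,0\leq i\leq d}$. By Cramer's rule we may take $A_j,B_j\in\Z[z]$ with coefficients at most $(8N)^{d^2+O_r(d)}$.

Let $Y=(4/q)^{r/2}\prod_{n\in T}y_n$. Then $Y^2=P(\tau)$, and at $v\in V$ the series $\sqrt P$ takes the value $\varepsilon_T(v)Y$ at $\tau$. Suppose $b_T\geq0$; otherwise use $-Y$ in place of $Y$. Since $A_jB_{j+1}-A_{j+1}B_j$ is a nonzero constant, the rational number $R=A_j(\tau)Y-B_j(\tau)$ is nonzero for one of any two consecutive $j$.

At a finite place $v\in V$, we have $\log|R|_v\leq-dw_v$ if $\varepsilon_T(v)=1$, and $\log|R|_v\leq(d+r/2)w_v$ otherwise. At other finite places, $\log|R|_v\leq0$. The same bounds hold at the real place after adding $(d^2+O_r(d))\log 8N$. The places with $\varepsilon_T(v)=-1$ have total weight at most $H/2$. So the product formula gives
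$$d\,b_T\leq rH/4+(d^2+O_r(d))\log8N.$$
Choose $j$ with $R\neq0$ and $0<d-\sqrt{rH/(4\log8N)}\leq r$.
\end{proof}

Let $\mathcal Y=\{\pm y_n:n\in S\}$, let $q_0$ be the odd part of $q$, and put $D(y,y')=\gcd(y-y',q_0)$. For $y'\neq\pm y$, let $\kappa(y,y')$ be the signed squarefree part of $(y-y')/D(y,y')$, and let $g(y,y')$ be the odd part of $|\kappa(y,y')|$. For $y'=\pm y$, set both equal to $1$.

Each prime power exactly dividing $q_0$ divides one of $y\pm y'$ and is coprime to the other. Since $y_n^2-y_{n'}^2=q(n-n')$, for $n\neq n'$ we get
\begin{equation}\label{eq:g}
g(y_n,\pm y_{n'})\mid n-n',\qquad g(y_n,y_{n'})\,g(y_n,-y_{n'})\,(n-n')\in\{\pm1,\pm2\}\cdot\Q^{\times2}.
\end{equation}

\begin{lem}\label{lem:rankone}
Let $p\mid q_0$, and let $\mathcal Y_p=\{\varepsilon_n(p)y_n:n\in S\}$. There are signs $\alpha_y,\beta_{y'}$ such that $\leg{\kappa(y,y')}p=\alpha_y\beta_{y'}$ for all $y\in\mathcal Y_p$ and $y'\in-\mathcal Y_p$ with $y'\neq-y$.
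\end{lem}
\begin{proof}
We have $y-y'\equiv2\sqrt a\not\equiv0\pmod p$. So the symbol is a fixed sign times $\leg{D(y,y')}p$. Fix $y''\in\mathcal Y$. Among three elements lying in two classes, an odd number of pairs lie in the same class. Hence $q_0D(y,y')D(y,y'')D(y',y'')$ is a square. Take Legendre symbols of the parts prime to $p$.
\end{proof}

The last lemma, an application of the square sieve \cite{HB}, will ensure that these conditions are not vacuous.

\begin{lem}\label{lem:square}
If $K\geq N^{1/4}$ and $1\leq|s|\leq N$, then $s(n-n')$ is a nonzero square for $O(K^{3/2}\log^2 2N)$ pairs $(n,n')\in S^2$.
\end{lem}
\begin{proof}
Let $\ell,\ell'$ run over the $L$ primes in $(\sqrt K,2\sqrt K]$. Only $O(1)$ of them divide any nonzero $s(n-n')$. By \eqref{eq:bilinear}, $L^2$ times the number of pairs is
$$\ll\sum_{n,n'}\Big(\sum_\ell\leg{s(n-n')}\ell\Big)^2\ll LK^2+\sqrt K\sum_{\ell\neq\ell'}c(\ell\ell')\ll LK^2+\sqrt K(KL^2+K^2).$$
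The result follows since $L\gg\sqrt K/\log K$.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\alpha=1/4+\epsilon<1$, and suppose that $Q_4(N)/N^\alpha$ is unbounded. Let $N\to\infty$ through values at which this ratio exceeds all its earlier values. Choose a progression containing $K=Q_4(N)\geq N^\alpha$ fourth powers, with set of positions $S$. For $e\leq N$, each class modulo $e$ contains at most
\begin{equation}\label{eq:spread}
Q_4(\lceil N/e\rceil)\leq2Ke^{-\alpha}
\end{equation}
elements of $S$.

We may assume $\gcd(a,q)=1$. Indeed, after dividing by the gcd, the terms indexed by $S$ are fourth powers times a common fourth-power-free integer $c$. This $c$ is coprime to the new difference, so $S$ lies in one class modulo $c$. The choice of $N$ forces $c=1$. Lemma~\ref{lem:small} and Theorem~\ref{thm:height} now give
\begin{equation}\label{eq:H}
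N^{\epsilon/2}\leq H\leq N^{O(1)}.
\end{equation}

For even $r$, let $T$ be uniform in $S^r$. It is trivial with probability $O_r(K^{-r/2})$. For $J\subset V$, write $\varepsilon_T(J)=\prod_{v\in J}\varepsilon_T(v)$. Then
\begin{equation}\label{eq:positive}
\E\,\varepsilon_T(J)=\Big(\frac1K\sum_{n\in S}\prod_{v\in J}\varepsilon_n(v)\Big)^r\geq0.
\end{equation}
Take a fixed $r$ with $K^{r/2}\geq H^2$. By \eqref{eq:positive} and Lemma~\ref{lem:bias}, $\sum w_v^2\leq\E\,b_T^2\ll H\log N$. So the places with $w_v>\log^2N$ have total weight $o(H)$.

Fix a small $\delta>0$. Let $V'$ be the set of primes $p\in V$ with $p>H^{2-\delta}$ and $w_p\leq\log^2N$.

\begin{claim}\label{claim:sparse}
We have $\sum_{p\in V'}w_p=(1-o(1))H$.
\end{claim}
\begin{poc}
Put $R=K^{1/8}$, and call $(y,y')$ \emph{heavy} if $g(y,y')\geq R$. Choose $\sigma_{nn'}=\pm1$ such that $(y_n,\sigma_{nn'}y_{n'})$ is heavy, and put $\sigma_{nn'}=0$ if there is no such sign. By \eqref{eq:g} and Lemma~\ref{lem:square}, summed over $|s|\leq2R^2$, only $o(K^2)$ pairs have $\sigma_{nn'}=0$. Lemma~\ref{lem:bias} with $r=4$ gives
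$$\sum_{v\in V}w_v\Big(K^{-2}\sum_{n,n'}\sigma_{nn'}\varepsilon_n(v)\varepsilon_{n'}(v)\Big)^2\ll\sqrt{H\log N}+H/K^2=o(H).$$
Call a prime $p\mid q_0$ \emph{typical} if $\varepsilon_n(p)\varepsilon_{n'}(p)=-\sigma_{nn'}$ for at least $K^2/3$ pairs. The other odd primes in $V$ have total weight $o(H)$. By \eqref{eq:H}, it suffices to show that there are at most $X^{1/2}N^{o(1)}$ typical primes up to $X=H^{2-\delta}$.

For odd $m\geq1$, let $M_m$ be the $\mathcal Y\times\mathcal Y$ matrix with entry $\leg{\kappa(y,y')}m$ at heavy pairs and $0$ elsewhere. If $p$ is typical, then $\mathcal Y_p\times(-\mathcal Y_p)$ contains at least $K^2/3$ heavy pairs. By Lemma~\ref{lem:rankone}, $M_p$ has operator norm at least $K/3$. So for fixed $j$, the number of typical $p\leq X$ is at most
\begin{equation}\label{eq:trace}
(3/K)^{2j}\sum_{m\leq X,\ m\text{ odd}}\operatorname{tr}\big((M_mM_m^{\mathsf T})^j\big).
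\end{equation}
Expand the trace over closed walks of length $2j$ in $\mathcal Y$ with heavy steps. Each walk contributes $\sum_m\leg{\Delta}m$, where $\Delta$ is the product of its values of $\kappa$ and $|\Delta|\leq(2N)^{2j}$. If $\Delta$ is not a square, this sum has absolute value at most $X^{1/2}N^{o(1)}$, by \eqref{LH} and Perron's formula.

It remains to bound the proportion of walks with $\Delta$ a square. Choose the $2j$ vertices independently and uniformly. Let $g_1,\ldots,g_{2j}$ be the values of $g$ on the steps, and put $g_i'=\gcd(g_i,g_1\cdots g_{i-1})$. For $i<2j$, condition on the vertices up to the start of the $i$-th step. By \eqref{eq:g} and \eqref{eq:spread}, the conditional mean of $g_i'^{\,\alpha}$ is at most twice the number of divisors of $g_1\cdots g_{i-1}$. Hence
$$\E\prod_{i<2j}g_i'^{\,\alpha}\leq N^{o(1)}.$$
If all steps are heavy and $\Delta$ is a square, every prime dividing some $g_i$ divides at least two of them. Then $\prod_{i\leq2j}g_i'\geq R^j$, and so $\prod_{i<2j}g_i'\geq R^j/N$. By Markov's inequality this has probability at most $N^{o(1)}(R^j/N)^{-\alpha}$. For a large fixed $j$ this is below $1/X$, by \eqref{eq:H}. Thus \eqref{eq:trace} is at most $X^{1/2}N^{o(1)}$.
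\end{poc}

Put $W=\sum_{p\in V'}w_p^2$. Since $w_p\geq\log p$, Claim~\ref{claim:sparse} gives
\begin{equation}\label{eq:lower}
W\geq(2-\delta-o(1))H\log H.
\end{equation}
For an upper bound we adapt the spectral proof \cite{BN,FT,NS} of the linear programming bound to weighted coordinates.

\begin{claim}\label{claim:LP}
We have $W\leq\big(\frac1{2\alpha}+o(1)\big)H\log H$.
\end{claim}
\begin{poc}
Fix a large $m$. Consider the symmetric matrix indexed by the sets $J\subset V'$ with $|J|\leq m$, whose $(J,J')$ entry is $w_p$ if $J\triangle J'=\{p\}$ and $0$ otherwise. It has at most $H^m$ rows. Let $\theta$ be its largest eigenvalue, and $(c_J)$ a corresponding nonnegative unit eigenvector.

Let $e_i$ be the vector with entries $\prod_{p\in J}w_p$ for $|J|=i$ and $0$ elsewhere. Since $\max_{V'} w_p^2=o(W)$, we have $\|e_i\|^2\sim W^i/i!$. The matrix coefficient between the unit vectors in the directions $e_{i-1}$ and $e_i$ is $i\|e_i\|/\|e_{i-1}\|\sim\sqrt{iW}$. Testing against the sum of these unit vectors over $m-\sqrt m\leq i\leq m$ gives
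\begin{equation}\label{eq:theta}
\theta^2\geq\big(4-O(m^{-1/2})-o(1)\big)mW.
\end{equation}

Let $r$ be the least even integer with $K^{r/2}\geq H^{m+2}$. By \eqref{eq:H}, $r$ is bounded and
$$r\log N\leq\frac{2m+O_\epsilon(1)}\alpha\log H.$$
Put $f(T)=\sum_Jc_J\varepsilon_T(J)$. Both $f$ and $(b_T-\theta)f$ are nonnegative combinations of the functions $\varepsilon_T(J)$ with $J\subset V$. By \eqref{eq:positive},
$$\E\,(b_T-\theta)f^2\geq0,\qquad \E f^2\geq1.$$
For trivial $T$ we have $b_T=H$ and $f(T)^2\leq H^m$, so these tuples contribute $o(1)$ to $\E\,b_Tf^2$. Applying Lemma~\ref{lem:bias} to the others yields $\theta^2\leq(1+o(1))rH\log N$. Compare this with \eqref{eq:theta}, and let $m\to\infty$ after $N\to\infty$.
\end{poc}

By \eqref{eq:lower} and Claim~\ref{claim:LP}, $2-\delta\leq1/(2\alpha)$. Since $\alpha>1/4$, this is false for small $\delta$.
\end{proof}

\end{document}
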